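\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[From finiteness properties to hyperbolicity of quotients]{From finiteness properties of normal subgroups to hyperbolicity of quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a hyperbolic group $G$ and a normal subgroup $N$ of type $FP_\infty$, we prove that $G/N$ is hyperbolic. It follows that no hyperbolic group maps onto $\Z^2$ with kernel of type $F$, that no closed negatively curved manifold fibres over a torus of dimension at least two, and that normal subgroups of type $F_\infty$ in hyperbolic groups have polynomially bounded Dehn function. This extends a theorem of Mosher, who assumed $N$ to be hyperbolic. The proof takes the uniform pushing moves with which Llosa Isenrich bounded Dehn functions of coabelian subgroups and iterates them all the way to the boundary of $G$.
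\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a group extension $1\to N\to G\to Q\to 1$ is to decide how much of the geometry of $G$ survives in $Q$. The answer depends on the finiteness properties of $N$. For instance, if $G$ is finitely presented, then so is $Q$ as soon as $N$ is finitely generated. We study this problem for hyperbolic groups, that is, for finitely presented groups with linear Dehn function \cite{Gro87}.

Two classical results mark the extremes. Rips showed that every finitely presented group is the quotient of a hyperbolic group by a finitely generated normal subgroup \cite{Rip82}. Mosher showed that if $G$ is hyperbolic and $N$ is hyperbolic and non-elementary, then $Q$ is hyperbolic \cite{Mos96}. The subgroups between these extremes have come into view more recently. Brady found a finitely presented non-hyperbolic subgroup of a hyperbolic group \cite{Bra99}, and Italiano, Martelli and Migliorini found one of type $F$ \cite{IMM23}. Both are kernels of maps onto $\Z$. Kropholler and Llosa Isenrich then constructed maps from hyperbolic groups onto $\Z^k$, for all $k\geq 2$, with finitely presented kernel \cite{KL23}. Llosa Isenrich and Py constructed, for every $n$, such a map onto $\Z^2$ whose kernel is of type $F_n$ but not $F_{n+1}$ \cite{LP23}. So for no fixed $n$ can type $F_n$ replace the hyperbolicity of $N$ in Mosher's theorem. This leaves open whether type $F_\infty$ or type $F$ can, and to our knowledge the answer was unknown even for $Q=\Z^2$. We show that they can.

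\begin{theorem}\label{thm:normal}
Let $G$ be a hyperbolic group and let $N$ be a normal subgroup of type $FP_\infty(R)$ for some non-zero commutative ring $R$. Then $G/N$ is hyperbolic.
\end{theorem}

Mosher's proof builds a quasi-isometric section $Q\to G$ from triples of points in $\partial N$, and Mj and Sardar carried this over to metric bundles with hyperbolic fibres \cite{MS12}. It has no counterpart when $N$ is not hyperbolic. In another direction, Sauer and Weis pass polynomial homological filling functions from $G$ and $N$ to $Q$, provided that $N$ is polynomially distorted \cite{SW26}. We assume nothing about the geometry of $N$.

Theorem \ref{thm:normal} is a special case of the next result, which needs only finitely many degrees and applies to commensurated subgroups.

\begin{theorem}\label{thm:main}
Let $G$ be a hyperbolic group, let $R$ be a non-zero commutative ring and let $m>\dim\partial G$. If $H\leq G$ is a commensurated subgroup of type $FP_m(R)$, then the coset graph of $G/H$ is hyperbolic.
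\end{theorem}

For a normal subgroup the coset graph is a Cayley graph of the quotient; see Section \ref{sec:background} for the definitions. The condition on $m$ cannot be relaxed to $m\geq\dim\partial G$, since Rips' construction gives a map onto $\Z^2$ with finitely generated kernel and $\dim\partial G=1$. For torsion-free $G$ of cohomological dimension two, normal $H$ and $R=\Z$, the theorem also follows by combining Mosher's result with Gersten's subgroup theorem \cite{Ger96}.

Our starting point is Llosa Isenrich's quantified version \cite{Llo24} of an argument of Renz \cite{Ren88}. There the finiteness properties of a coabelian subgroup are turned into a finite list of local moves, each making definite progress in the quotient at a uniformly bounded cost. The moves are used to push fillings towards the subgroup. We push chains away from it, along a geodesic ray in $Q$, and keep track of supports instead of areas. Uniformity makes the pieces of a chain travel along quasi-geodesics, so they converge in $\partial G$. A dimension argument produces a boundary point from which some chain cannot be homologically detached. This property survives when an arbitrary loop of $Q$ is spliced into the ray. As a result every loop in $Q$ lifts, up to backtracking, to a loop of comparable length in $G$, and $Q$ inherits the linear isoperimetric inequality.

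Several ingredients have precedents. Limit sets of iterated pushing maps are studied by Bieri and Geoghegan \cite{BG16}. Endpoint maps of quasi-geodesic flows are central to the work of Calegari \cite{Cal06} and Frankel \cite{Fra18} on $3$-manifolds. Our essential boundary points are modelled on the Conley index \cite{Con78}, and we find them by the usual local-to-global argument of sheaf theory.

The first application concerns fibrations.

\begin{corollary}\label{cor:fibre}
No hyperbolic group admits a surjection onto $\Z^k$, $k\geq2$, with kernel of type $FP_\infty(R)$. If a closed negatively curved manifold is a fibre bundle with connected fibre over a closed aspherical manifold $W$, then $\pi_1(W)$ is hyperbolic. In particular, $W$ is not a torus of dimension at least two.
\end{corollary}

In constant curvature, torus bases can also be excluded using the Euler characteristic and $L^2$-torsion; see \cite{Luc02} for these invariants.

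Finitely presented normal subgroups of hyperbolic groups have polynomially bounded Dehn function if the quotient is free \cite{GS02} or abelian \cite{Llo24}. For subgroups of type $F_\infty$ we can now drop every assumption on the quotient.

\begin{corollary}\label{cor:dehn}
Let $N$ be a finitely presented normal subgroup of a hyperbolic group $G$. If $N$ is of type $FP_m(R)$ for some $m>\dim\partial G$, then its Dehn function is bounded above by a polynomial.
\end{corollary}

Finally, our method constrains the BNSR invariants themselves. For a closed hyperbolic $3$-manifold their components are the open fibred faces of the Thurston norm ball \cite{Thu86,BNS87}, so each lies in an open hemisphere. This feature turns out to be general.

\begin{theorem}\label{thm:sigma}
Let $G$ be a hyperbolic group and let $m>\dim\partial G$. Then every connected component of $\Sigma^m(G,\Z)$ is contained in an open hemisphere of the character sphere.
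\end{theorem}

\noindent{\bf Structure.} Section \ref{sec:background} collects the background. In Section \ref{sec:flows} we define chain flows and prove that they have essential boundary points. Section \ref{sec:quotients} uses these points to lift loops and proves Theorems \ref{thm:normal} and \ref{thm:main} and Corollary \ref{cor:fibre}. Corollary \ref{cor:dehn} and Theorem \ref{thm:sigma} are proved in Section \ref{sec:applications}.

\section{Finiteness properties and boundaries of hyperbolic groups}\label{sec:background}

Throughout, $R$ is a non-zero commutative ring and $G$ is a hyperbolic group with a finite symmetric generating set $S\not\ni 1$ and word metric $d$. The compactification $\overline G=G\cup\partial G$ is metrisable, and we fix a compatible metric $\rho$ on it.

For $L\geq1$, an \emph{$L$-quasi-geodesic} is a sequence $(x_n)$ in $G$, indexed by an interval of integers, such that $|n-k|/L\leq d(x_n,x_k)\leq L|n-k|$ for all $n$ and $k$. We regard geodesics as $1$-quasi-geodesics. We will use three standard consequences of the stability of quasi-geodesics and the slimness of triangles; see \cite[III.H.1 and III.H.3]{BH99}.
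\begin{itemize}
\item[(H1)] Given $L$ and $\epsilon>0$, every $L$-quasi-geodesic that stays far enough from $1$ has $\rho$-diameter at most $\epsilon$. In particular, two points at bounded $d$-distance are $\rho$-close once they are far from $1$.
\item[(H2)] Given $L$, there is an integer $D\geq 0$ such that, in every hexagon whose sides are finite $L$-quasi-geodesics, each side lies in the $D$-neighbourhood of the union of the other five.
\item[(H3)] Every quasi-geodesic ray converges to a point of $\partial G$. Two rays with the same limit are at finite Hausdorff distance.
\end{itemize}

The boundary $\partial G$ has finite topological dimension \cite{Gro87}, and for torsion-free $G$ this dimension is $\operatorname{cd}(G)-1$ \cite{BM91}. We need two facts about compact metrisable spaces \cite{HW41}, where $\dim\emptyset=-1$. If $\dim K\leq n$, then every point of $K$ has arbitrarily small open neighbourhoods whose frontiers in $K$ have dimension at most $n-1$. A closed subset of a finite union of closed sets of dimension at most $n-1$ has dimension at most $n-1$.

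To recognise hyperbolicity we use the following form of Gromov's criterion.

\begin{theorem}[{see \cite[Theorem III.H.2.9]{BH99}}]\label{thm:criterion}
Let $\cB$ be a connected graph, and let $\cB_\kappa$ be obtained from it by attaching a $2$-cell along every closed edge path of length at most $\kappa$. Suppose that for some $\kappa$ and $C$, every closed edge path of length $l$ has a filling in $\cB_\kappa$ with at most $Cl$ cells. Then $\cB$ is hyperbolic.
\end{theorem}

A subgroup $H\leq G$ is \emph{commensurated} if $H\cap gHg^{-1}$ has finite index in $H$ for every $g\in G$. Its \emph{coset graph} $\cB$ has vertex set $G/H$, with an edge between $gH$ and $gsH$ whenever $g\in G$, $s\in S$ and these cosets differ. The group $G$ acts on $\cB$, transitively on the vertices, and the vertex stabilisers $G_q$ are pairwise commensurable. The graph is connected. It is locally finite, since the $H$-orbit of each $sH$ is finite. The projection $\pi\colon G\to\cB$ is $1$-Lipschitz, and we write $o=\pi(1)$.

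A group $H$ is of type $FP_m(R)$ if the trivial module $R$ has a resolution by free $RH$-modules that are finitely generated in degrees at most $m$. It is of type $FP_\infty(R)$ if this holds for all $m$. Groups of type $F$ or $F_\infty$, and in particular hyperbolic groups, are of type $FP_\infty(R)$; see \cite[Chapter VIII]{Bro82}.

\begin{definition}
A \emph{module over $G$} is a free $R$-module with a chosen basis, together with a \emph{position} in $G$ for each basis element. The \emph{support} $\supp x\subset G$ of an element $x$ is the finite set of positions of the basis elements that occur in $x$ with non-zero coefficient. An $R$-linear map $f$ between such modules has \emph{displacement} at most $L$ if, for every basis element $e$, the set $\supp f(e)$ lies within $d$-distance $L$ of the position of $e$.
\end{definition}

A free $RG$-module with $RG$-basis $E$ becomes a module over $G$ if we give $ge$ the position $g$, for $g\in G$ and $e\in E$. Left multiplication is an isometry of $G$. So a map between submodules spanned by basis elements has finite displacement if it is equivariant under a subgroup that has finitely many orbits on the basis of its domain. This is the only way in which finiteness properties enter our proofs.

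Lastly, the character sphere $S(G)$ consists of the non-zero homomorphisms $\chi\colon G\to\R$ up to positive scaling. Fix a free $\Z G$-resolution $F$ of $\Z$ that is finitely generated in every degree, and such that no basis element maps to zero. For a $\Z G$-chain map $\phi\colon F\to F$ lifting the identity of $\Z$, put
\[
U_\phi=\{[\chi]\in S(G) : \chi>0 \text{ on } \supp\phi(e) \text{ for every $\Z G$-basis element $e$ of degree}\leq m\}.
\]
This set is open, as it is defined by finitely many strict inequalities.

\begin{theorem}[{Bieri--Renz \cite[Theorem 4.1]{BR88}}]\label{thm:BR}
The invariant $\Sigma^m(G,\Z)$ is the union of the sets $U_\phi$.
\end{theorem}

Bieri and Renz measure the height of a chain $x$ by a valuation that differs from $\min\chi(\supp x)$ by a bounded amount. Replacing $\phi$ by a power converts their formulation into ours.

\section{From chain flows to essential boundary points}\label{sec:flows}

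This section contains the topological part of the argument. It concerns any sequence of chain maps that moves supports along uniform quasi-geodesics.

\subsection{Preliminary definitions and results}

\begin{definition}\label{def:flow}
Let $Y_0,Y_1,\dots$ be chain complexes of modules over $G$, concentrated in degrees $0,\dots,m$. Suppose that each has a surjective augmentation $\aug$ from its degree $0$ part to $R$ with $\aug\circ\,\partial=0$. Let $T_n\colon Y_n\to Y_{n+1}$ be chain maps that preserve the augmentations.

Consider a finite or infinite sequence of basis elements $e_k\in Y_k$, $k=n,n+1,\dots$, in which $e_{k+1}$ occurs in $T_k(e_k)$. The sequence of their positions is called a \emph{trajectory}. It \emph{starts in} $x\in Y_n$ if $e_n$ occurs in $x$.

We call $(Y_n,T_n)$ a \emph{chain flow} of length $m$ if there is an $L$ such that all differentials have displacement at most $L$ and all trajectories are $L$-quasi-geodesics.
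\end{definition}

Fix a chain flow and let $Y_\infty$ be the direct limit of the complexes $Y_n$. If $x\in Y_\infty$ is represented by $x(n)\in Y_n$, we write $x(k)$ for the image of $x(n)$ in $Y_k$, $k\geq n$. Every basis element that occurs in $x(k)$ ends a trajectory starting in $x(n)$. The \emph{limit set} of $x$ is
\[
\Lambda(x)=\bigcap_{k}\ \overline{\bigcup_{k'\geq k}\supp x(k')}\ \subset\ \overline G .
\]
It does not depend on the representative.

\begin{lemma}\label{lem:limit}
Let $x,y\in Y_\infty$ be chains of the same degree.
\begin{enumerate}
\item The set $\Lambda(x)$ is a closed subset of $\partial G$, and it is empty only if $x=0$. Every neighbourhood of $\Lambda(x)$ in $\overline G$ contains $\supp x(k)$ for all large $k$.
\item We have $\Lambda(x\pm y)\subset\Lambda(x)\cup\Lambda(y)$ and $\Lambda(\partial x)\subset\Lambda(x)$.
\item If $x(n)$ represents $x$, then every point of $\Lambda(x)$ is the limit of an infinite trajectory starting in $x(n)$.
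\item Let $K',K''\subset\partial G$ be closed and suppose that $\Lambda(x)\cap K'\cap K''=\emptyset$. Then $x=x'+x''$ with $\Lambda(x')\cap K'=\emptyset$ and $\Lambda(x'')\cap K''=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trajectories starting in $x(n)$ are $L$-quasi-geodesics that issue from a finite set. So they move away from $1$ at a uniform rate, and so do the sets $\supp x(k)$. Part (1) follows from this and the compactness of $\overline G$. The first inclusion in (2) is clear. The second follows from (H1), because $\partial$ has displacement at most $L$.

By (H1), for every $\epsilon>0$ there is a $k_\epsilon$ with the following property:
\begin{equation}\label{eq:tails}
\text{on a trajectory starting in $x(n)$, the terms of index $\geq k_\epsilon$ are pairwise $\epsilon$-close for $\rho$.}
\end{equation}

For (3), let $\xi\in\Lambda(x)$. Choose finite trajectories starting in $x(n)$ whose lengths tend to infinity and whose endpoints converge to $\xi$. There are only finitely many possibilities for the basis element of any given index. Hence a subsequence converges termwise to an infinite trajectory. By \eqref{eq:tails}, its terms of index at least $k_\epsilon$ lie within $\epsilon$ of $\xi$.

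For (4), we may assume that $x\neq0$ and that $K'$ and $K''$ are non-empty. By compactness there is an $\epsilon>0$ such that every point of $\Lambda(x)$ has $\rho$-distance more than $3\epsilon$ from at least one of $K'$ and $K''$. Choose $k\geq k_\epsilon$ such that $\supp x(k)$ lies within $\epsilon$ of $\Lambda(x)$. Let $x'$ be represented by the sum of those terms of $x(k)$ whose positions have distance more than $2\epsilon$ from $K'$. Let $x''$ be represented by the remaining terms; their positions have distance more than $2\epsilon$ from $K''$. A trajectory starting in either summand extends backwards to one starting in $x(n)$. By (3) and \eqref{eq:tails}, the limit set of each summand therefore lies within $\epsilon$ of its support at time $k$.
\end{proof}

\begin{definition}\label{def:essential}
A point $\xi\in\partial G$ is \emph{essential} for the flow if there is a chain $a\in Y_\infty$, of some degree $j<m$, such that
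\[
\xi\notin\Lambda(\partial a)\qquad\text{and}\qquad \xi\in\Lambda(a-\partial b)\ \text{ for every $(j+1)$-chain } b\in Y_\infty .
\]
We call $a$ a \emph{witness} for $\xi$. In degree $0$ we read $\partial a=0$.
\end{definition}

Taking $b=0$ shows that $\xi\in\Lambda(a)$. The example to keep in mind is the suspension flow of a pseudo-Anosov map. There a short arc in the fibre that crosses a stable leaf is a witness for the common endpoint of the orbits through that leaf.

\begin{theorem}\label{thm:essential}
Every chain flow of length $m>\dim\partial G$ has an essential point.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:essential}}

Suppose that no point is essential. Given a $j$-chain $a$ and a closed set $K\subset\partial G$, say that a $(j+1)$-chain $b$ \emph{clears $a$ from $K$} if $\Lambda(a-\partial b)\cap K=\emptyset$.

\begin{lemma}\label{lem:clear}
Let $K\subset\partial G$ be closed with $\dim K\leq n$, and let $a$ be a chain of degree $j\leq m-1-n$ with $\Lambda(\partial a)\cap K=\emptyset$. Then some chain clears $a$ from $K$.
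\end{lemma}

The lemma gives the required contradiction. Indeed, take $K=\partial G$ and $n=\dim\partial G$, and let $a$ be a $0$-chain with $\aug(a)=1$. We obtain $b$ with $\Lambda(a-\partial b)=\emptyset$. By Lemma \ref{lem:limit}(1) we have $a=\partial b$, so $1=\aug(a)=0$ in $R$.

\begin{proof}[Proof of Lemma \ref{lem:clear}]
We use induction on $n$. If $n=-1$, then $K$ is empty and we take $b=0$. Let $n\geq0$, so that $j<m$.

We first show how to patch. Suppose that $b'$ and $b''$ clear $a$ from closed sets $K'$ and $K''$ respectively, and that $\dim(K'\cap K'')\leq n-1$. The limit set of
\[
\partial(b'-b'')=(a-\partial b'')-(a-\partial b')
\]
misses $K'\cap K''$, and $b'-b''$ has degree $j+1\leq m-1-(n-1)$. By induction, some chain $c$ clears $b'-b''$ from $K'\cap K''$. Lemma \ref{lem:limit}(4) now gives
\[
b'-b''-\partial c=x'-x'',\qquad \Lambda(x')\cap K'=\emptyset,\qquad\Lambda(x'')\cap K''=\emptyset .
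\]
Put $b=b'-x'=b''-x''+\partial c$. Then
\[
a-\partial b=(a-\partial b')+\partial x'=(a-\partial b'')+\partial x''.
\]
By Lemma \ref{lem:limit}(2), the first expression shows that $\Lambda(a-\partial b)$ misses $K'$, and the second that it misses $K''$. So $b$ clears $a$ from $K'\cup K''$.

Now let $\xi\in K$. Since $a$ is not a witness for $\xi$, some chain clears $a$ from $\{\xi\}$. Limit sets are closed, so the same chain clears $a$ from a closed neighbourhood of $\xi$. By compactness, $K$ is covered by finitely many relatively open sets $U_1,\dots,U_r$ whose frontiers in $K$ have dimension at most $n-1$, and such that $a$ can be cleared from each $\overline{U_i}$. Put $K_i=\overline{U_i}\setminus(U_1\cup\dots\cup U_{i-1})$. These closed sets cover $K$. The intersection of $K_i$ with $K_1\cup\dots\cup K_{i-1}$ lies in the union of the frontiers of $U_1,\dots,U_{i-1}$, so it has dimension at most $n-1$. Patching $r-1$ times clears $a$ from $K$.
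\end{proof}

\section{Quotients of hyperbolic groups}\label{sec:quotients}

We now prove Theorem \ref{thm:main} and derive Theorem \ref{thm:normal} and Corollary \ref{cor:fibre} from it. Let $G$, $H$ and $m$ be as in Theorem \ref{thm:main}. Finite graphs are hyperbolic, so we assume that the coset graph $\cB$ is infinite. The main step is a lifting property for its loops.

\begin{lemma}\label{lem:lift}
There is a constant $C$ with the following property. For every closed edge path $w$ of length $l\geq1$ in $\cB$, there is a sequence $v_0,v_1,\dots,v_k=v_0$ in $G$ such that
\begin{enumerate}
\item $k\leq Cl$, and $d(v_i,v_{i+1})\leq C$ for all $i$;
\item the vertices $\pi(v_i)$ and $\pi(v_{i+1})$ are equal or adjacent, and the closed edge path that they trace out is freely homotopic in the graph $\cB$ to a $G$-translate of $w$.
\end{enumerate}
\end{lemma}

We postpone its proof and first deduce the theorem.

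\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a finite presentation of $G$ on the generating set $S$. Choose $\kappa\geq C+1$ at least as large as the length of every relator. Given $w$, join consecutive terms of the sequence from Lemma \ref{lem:lift} by geodesics. The resulting loop in the Cayley graph has length at most $C^2l$. Since $G$ is hyperbolic, it bounds a van Kampen diagram with at most $C'l$ cells, where $C'$ does not depend on $w$.

The map $\pi$ sends edges to edges or vertices. So it takes this diagram to a filling in $\cB_\kappa$ with at most $C'l$ cells. The image of the geodesic from $v_i$ to $v_{i+1}$ can be exchanged for the edge or vertex spanned by $\pi(v_i)$ and $\pi(v_{i+1})$ at the cost of one more cell. Neither free homotopies in the graph nor translations affect the area. Hence $w$ has a filling with at most $(C'+C)l$ cells, and Theorem \ref{thm:criterion} applies.
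\end{proof}

To prove Lemma \ref{lem:lift} we need a supply of moves. Take a free $RH$-resolution of $R$ that is finitely generated in degrees at most $m$, discard the higher degrees, and induce up to $G$. The result is a complex $M$ of finitely generated free $RG$-modules, which we regard as modules over $G$. It splits as
\[
M=\bigoplus_{q\in G/H}M_q,\qquad gM_q=M_{gq},
\]
where $M_q$ is spanned by the basis elements with position in the coset $q$. Each $M_q$ is the part in degrees at most $m$ of a free $RG_q$-resolution of $R$, and $G_q$ has finitely many orbits on its basis. The same is then true for every finite index subgroup of $G_q$.

The next lemma is a chain level version, for an arbitrary quotient, of the finite list of moves in \cite{Llo24}.

\begin{lemma}\label{lem:moves}
There are an integer $L\geq1$ and, for every oriented edge $(p,q)$ of $\cB$, an augmentation preserving chain map $\tau_{p,q}\colon M_p\to M_q$ of displacement at most $L$, with the following property. If $w$ is a closed edge path based at $o$ and $\tau_w\colon M_o\to M_o$ is the composition of the maps along its edges, then
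\[
\tau_w-\id=\partial\sigma_w+\sigma_w\partial\quad\text{in degrees less than } m,
\]
for a chain homotopy $\sigma_w$ of finite displacement.
\end{lemma}

\begin{proof}
For each of the finitely many neighbours $q$ of $o$, the comparison theorem for resolutions gives an augmentation preserving chain map $M_o\to M_q$ that is equivariant under $G_o\cap G_q$. This group has finite index in $G_o$, so the map has finite displacement. Let $L$ bound these displacements. Every oriented edge $(p,q)$ is a translate of an edge leaving $o$, and we let $\tau_{p,q}$ be a corresponding translate of the chosen map. It is equivariant under $G_p\cap G_q$ and has displacement at most $L$.

The map $\tau_w$ is equivariant under the intersection of the stabilisers of the vertices of $w$, which has finite index in $G_o$. The comparison theorem for this subgroup gives an equivariant chain homotopy $\sigma_w$. Being equivariant, it has finite displacement.
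\end{proof}

We have no control over the displacement of $\sigma_w$ in terms of the length of $w$, and we will not need any.

\begin{proof}[Proof of Lemma \ref{lem:lift}]
The graph $\cB$ is infinite, connected and locally finite, so it contains a geodesic ray $o=q_0,q_1,q_2,\dots$. Put $Y_n=M_{q_n}$ and $T_n=\tau_{q_n,q_{n+1}}$. Enlarge $L$ so that it also bounds the displacement of the differential of $M$. A trajectory $(x_n)$ has $\pi(x_n)=q_n$. Since $\pi$ is $1$-Lipschitz,
\begin{equation}\label{eq:qg}
|n-k|\leq d(x_n,x_k)\leq L|n-k|\qquad\text{and}\qquad d(1,x_n)\geq n .
\end{equation}
So $(Y_n,T_n)$ is a chain flow of length $m$. By Theorem \ref{thm:essential} it has an essential point $\xi$. Fix a witness $a$, represented at time $n_0$, and let $D_0$ be the $d$-diameter of $\supp a(n_0)$. By Lemma \ref{lem:limit}(3), there is a trajectory $(z_n)_{n\geq n_0}$ that starts in $a(n_0)$ and converges to $\xi$. Let $D$ be the constant from (H2). None of these choices depends on $w$.

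Now let $w$ be a closed edge path of length $l\geq 1$. After a translation we may assume that it is based at $o$. Put
\[
r=Ll+D+1 .
\]

\smallskip
\emph{Step 1: splicing $w$ into the ray.} For $t\geq n_0$ choose $g_t\in G$ with $g_to=q_t$, and consider the maps $\tau_t=g_t\tau_wg_t^{-1}$ and $\sigma_t=g_t\sigma_wg_t^{-1}$ on $Y_t$. The displacement of $\sigma_t$ is finite and independent of $t$. As $a$ has degree less than $m$, we have
\begin{equation}\label{eq:splice}
a(t)+\partial\sigma_ta(t)=\tau_ta(t)-\sigma_t\partial a(t)
\end{equation}
in $Y_t$. We view these chains as elements of $Y_\infty$.

Since $\xi\notin\Lambda(\partial a)$, there is an $\epsilon>0$ such that $\supp\partial a(t)$ has $\rho$-distance more than $3\epsilon$ from $\xi$ for all large $t$. All positions in $Y_t$ have $d$-distance at least $t$ from $1$. So by (H1), for all large $t$ the support of $\sigma_t\partial a(t)$ has $\rho$-distance more than $2\epsilon$ from $\xi$. By (H1) and \eqref{eq:qg}, for all large $t$ every trajectory that starts at time $t$ has $\rho$-diameter at most $\epsilon$. Lemma \ref{lem:limit}(3) therefore shows that $\xi\notin\Lambda(\sigma_t\partial a(t))$ for all large $t$. Fix such a $t$ with $t>n_0+D_0+D+r$.

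Because $a$ is a witness, $\xi$ lies in the limit set of the left hand side of \eqref{eq:splice}. Lemma \ref{lem:limit}(2) then gives
\[
\xi\in\Lambda(\tau_ta(t)).
\]
So there is a trajectory $(y_n)_{n\geq t}$ that starts in $\tau_ta(t)$ and converges to $\xi$.

The map $\tau_t$ is a composition of $l$ maps of displacement at most $L$, one for each edge of $g_tw$. Tracing $y_t$ back through them, we find points $u_0,u_1,\dots,u_l=y_t$ of $G$ with $u_0\in\supp a(t)$ and $d(u_i,u_{i+1})\leq L$, which project to the successive vertices of $g_tw$. Tracing $u_0$ back further gives a trajectory $x_{n_0},\dots,x_t=u_0$ starting in $a(n_0)$.

\smallskip
\emph{Step 2: closing up.} The rays $(y_n)$ and $(z_n)$ have the same limit. By (H3) there is a number $D_1$ such that each $y_n$ lies within $D_1$ of some $z_k$. Projecting to $\cB$ gives $|n-k|\leq D_1$. Thus $d(y_n,z_n)\leq D_2:=(L+1)D_1$ for all $n\geq t$. Choose $n_1>t+r+D+D_2$ and consider the hexagon with sides
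\[
(z_n)_{n_0\leq n\leq n_1},\quad [z_{n_0},x_{n_0}],\quad (x_n)_{n_0\leq n\leq t},\quad [x_t,y_t],\quad (y_n)_{t\leq n\leq n_1},\quad [y_{n_1},z_{n_1}],
\]
where brackets denote geodesics. By (H2), each of the two points $z_{t\pm r}$ lies within $D$ of a point $p_\pm$ on one of the last five sides. Then $\pi(p_\pm)$ lies within $D$ of $q_{t\pm r}$.

The three geodesic sides project into the balls of radius $D_0$, $Ll$ and $D_2$ about $q_{n_0}$, $q_t$ and $q_{n_1}$ respectively. By our choices of $t$, $r$ and $n_1$, each of these balls has distance more than $D$ from $q_{t\pm r}$. So $p_\pm$ is of the form $x_n$ or $y_n$ with $|n-(t\pm r)|\leq D$. Since $r>D$, the point $p_-$ is some $x_n$ and the point $p_+$ is some $y_n$. With \eqref{eq:qg} we conclude that
\[
d(x_{t-r},z_{t-r})\leq(L+1)D\qquad\text{and}\qquad d(y_{t+r},z_{t+r})\leq(L+1)D .
\]

Consider the closed sequence
\[
x_{t-r},\dots,x_t=u_0,\ u_1,\dots,u_l=y_t,\ y_{t+1},\dots,y_{t+r},\ z_{t+r},\ z_{t+r-1},\dots,z_{t-r},\ x_{t-r}.
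\]
It has $l+4r+2\leq(4L+4D+7)l$ steps, each of length at most $\max\{L,(L+1)D\}$. Its projection runs along the ray from $q_{t-r}$ to $q_t$, around $g_tw$, on to $q_{t+r}$ and back along the ray to $q_{t-r}$. This path is freely homotopic in $\cB$ to $g_tw$. The bounds involve only $L$ and $D$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
A normal subgroup is commensurated, and its coset graph is a Cayley graph of the quotient. As $\dim\partial G$ is finite, Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibre}]
The first statement holds because $\Z^k$ is not hyperbolic for $k\geq2$. Now let $V\to E\to W$ be a bundle as in the second statement. Then $E$ is aspherical and $\pi_1(E)$ is hyperbolic. By the long exact homotopy sequence, $V$ is aspherical and $\pi_1(W)=\pi_1(E)/\pi_1(V)$. The fibre $V$ is a closed manifold, so $\pi_1(V)$ is of type $FP_\infty(\Z)$ and Theorem \ref{thm:normal} applies.
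\end{proof}

\section{Dehn functions and BNSR invariants}\label{sec:applications}

\subsection{Proof of Corollary \ref{cor:dehn}}

By Theorem \ref{thm:main}, it is enough to prove the following lemma. We follow the scheme of \cite{GS02,Llo24}, in which a filling is lowered one level at a time while its area grows by a bounded factor. The role of the Euclidean norm on the quotient is taken over by Rips' contraction of a hyperbolic group.

\begin{lemma}
Let $N$ be a finitely presented normal subgroup of $G$ such that $Q=G/N$ is hyperbolic. Then the Dehn function of $N$ is bounded above by a polynomial.
\end{lemma}

\begin{proof}
Choose a finite presentation of $G$ whose generating set $S$ contains a generating set of $N$. Give $Q$ the induced word metric $d_Q$, and write $|p|=d_Q(1,p)$. Let $\delta$ be a constant for the four point condition in $Q$. Fix a positive even integer $\Delta\geq4\delta$ that is at least the length of every relator. Call a subset of $Q$ \emph{small} if its diameter is at most $\Delta$.

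For $p\in Q\setminus\{1\}$, let $p'$ be the point at distance $\min\{\Delta/2,|p|\}$ from $p$ on a chosen geodesic from $p$ to $1$. We claim that
\begin{equation}\label{eq:rips}
d_Q(p,q)\leq\Delta\ \text{ and }\ |q|\leq|p|\quad\Longrightarrow\quad d_Q(p',q)\leq\Delta .
\end{equation}
This is clear if $|p|\leq\Delta/2$. Otherwise the four point condition gives
\[
d_Q(p',q)+|p|\leq\max\{d_Q(p,q)+|p'|,\ |q|+d_Q(p,p')\}+2\delta\leq|p|+\Delta/2+2\delta,
\]
which proves the claim. Let $Q_h$ be the ball of radius $h$ about $1$. For $h\geq1$, define $f_h\colon Q_h\to Q_{h-1}$ by $f_h(p)=p'$ if $|p|=h$, and $f_h(p)=p$ otherwise. Applying \eqref{eq:rips} at most twice to a pair of points shows that $f_h$ sends small sets to small sets.

Let $X$ be the $2$-complex with vertex set $G$, with an edge between any two distinct elements at distance at most $\Delta$, and with a $2$-cell along every closed edge path of length at most $\kappa$ whose vertices project to a small set. For $P\subset Q$, let $X_P$ be the subcomplex of cells all of whose vertices project into $P$.

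Let $P$ be small and non-empty. Then $X_P$ is connected, since each coset of $N$ is connected and every vertex of $X_P$ is equal or adjacent to a vertex over any given point of $P$. The finitely presented group $N$ acts properly and cocompactly on $X_P$. Hence $X_P$ is simply connected once $\kappa$ is large enough. There are only finitely many small sets up to translation, so we may fix one $\kappa\geq\Delta$ that works for all of them.

We now lift $f_h$ to a cellular map $X_{Q_h}\to X_{Q_{h-1}}$ that is the identity on $X_{Q_{h-1}}$. Send each remaining vertex $g$ to a vertex over $f_h(\pi(g))$ at distance at most $\Delta$ from $g$. A remaining edge over $P$ has endpoints whose images are at distance at most $3\Delta$, and we send it to a shortest path between them in $X_{f_h(P)}$. Here $P$ denotes the projection of the vertex set of the cell. Up to the action of $G$ there are only finitely many such configurations, so these paths have length bounded independently of $h$. The boundary of a remaining $2$-cell over $P$ then goes to a loop of bounded length in $X_{f_h(P)}$. For the same reason, this loop has a filling in $X_{f_h(P)}$ of area at most some constant $A\geq1$. So if a loop in $X_{\{1\}}$ has a filling of area $\alpha$ in $X_{Q_h}$, then it has one of area at most $A\alpha$ in $X_{Q_{h-1}}$.

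Finally, take a word of length $n\geq2$ in $S\cap N$ that represents the identity. By \cite[Lemma 2.2]{GS02}, it has a van Kampen diagram over our presentation of $G$ with area at most $Cn\log n$, all of whose vertices lie within $C\log n$ of the boundary. Here $C$ does not depend on the word. The diagram is a filling in $X_{Q_h}$ with $h\leq C\log n$. Lowering it $h$ times gives a filling in $X_{\{1\}}$ of area at most
\[
A^{C\log n}\cdot Cn\log n .
\]
This is polynomially bounded. Since $N$ acts properly and cocompactly on the simply connected complex $X_{\{1\}}$, the same holds for its Dehn function.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sigma}}

Let $R=\Z$, and let $F$ be the resolution from Theorem \ref{thm:BR}, restricted to degrees at most $m$. Suppose that $[\chi]\in U_\phi$, and put $Y_n=F$ and $T_n=\phi$ for all $n$. Each step of a trajectory has bounded length and increases $\chi$ by at least a fixed positive amount. As $\chi$ is Lipschitz, this defines a chain flow of length $m$.

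For $x\in F$, write $\Lambda_\phi(x)$ for the set of accumulation points of the sets $\supp\phi^k(x)$ as $k\to\infty$. In this notation, a chain $a\in F$ of degree $j<m$ is a witness for $\xi$ if and only if $\xi\notin\Lambda_\phi(\partial a)$ and $\xi\in\Lambda_\phi(\phi^na-\partial b)$ for all $n\geq0$ and all $(j+1)$-chains $b\in F$. If $a$ is a witness, then so is $\phi(a)$.

\begin{lemma}\label{lem:same}
If $U_\phi\cap U_\psi\neq\emptyset$, then the flows of $\phi$ and $\psi$ have the same essential points.
\end{lemma}

\begin{proof}
Let $[\chi]\in U_\phi\cap U_\psi$. Choose an equivariant chain homotopy $\sigma$ with $\psi-\id=\partial\sigma+\sigma\partial$ in degrees less than $m$; it has finite displacement. Points at which $\chi$ is large are far from $1$, and $\chi$ increases along the trajectories of both flows. So (H1) gives, for every $\epsilon>0$, a number $h(\epsilon)$ with the following property.
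\begin{itemize}
\item[($*$)] If $x$ has degree less than $m$ and $\chi\geq h(\epsilon)$ on $\supp x$, then for all $i,k\geq0$ the supports of $\phi^kx$, $\psi^ix$ and $\phi^k\sigma\psi^ix$ lie within $\rho$-distance $\epsilon$ of $\supp x$.
\end{itemize}

Let $a$ be a witness for $\xi$ with respect to $\phi$. There is an $\epsilon>0$ such that $\supp\phi^t\partial a$ has distance more than $2\epsilon$ from $\xi$ for all large $t$. Replacing $a$ by $\phi^ta$ for a large $t$, we may assume that $\supp\partial a$ has distance more than $2\epsilon$ from $\xi$ and that $\chi\geq h(\epsilon)$ on it. By ($*$),
\begin{equation}\label{eq:away}
\xi\notin\Lambda_\psi(\partial a)\qquad\text{and}\qquad\xi\notin\Lambda_\phi(\sigma\psi^i\partial a)\ \text{ for all } i\geq0 .
\end{equation}

Suppose that $a$ is not a witness for $\xi$ with respect to $\psi$. Then there are $n$ and $b$ such that $x=\psi^na-\partial b$ satisfies $\xi\notin\Lambda_\psi(x)$. As $k\to\infty$, the supports of $\psi^kx$ stay a fixed positive distance away from $\xi$, and the values of $\chi$ on them tend to infinity. By ($*$), applied with a smaller $\epsilon$, we have $\xi\notin\Lambda_\phi(\psi^kx)$ for large $k$. After replacing $n$ by $n+k$ and $b$ by $\psi^kb$, we may thus assume that $\xi\notin\Lambda_\phi(x)$. Summing the homotopy formula gives
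\[
a-\partial\Big(b-\sum_{i<n}\sigma\psi^ia\Big)=x-\sum_{i<n}\sigma\psi^i\partial a .
\]
By \eqref{eq:away}, the $\phi$-limit set of the right hand side misses $\xi$. This contradicts the choice of $a$. So $\xi$ is essential for $\psi$, and the lemma follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
To $[\chi]\in\Sigma^m(G,\Z)$ assign the set of essential points of any $\phi$ with $[\chi]\in U_\phi$. By Theorem \ref{thm:BR} and Lemma \ref{lem:same}, this set is well defined and locally constant in $[\chi]$. By Theorem \ref{thm:essential} it is non-empty. So for each component $\mathcal C$ there is a point $\xi\in\partial G$ that is essential for all $[\chi]\in\mathcal C$.

Let $(\gamma_n)$ be a geodesic ray from $1$ to $\xi$, and write $[\gamma_n]$ for the image of $\gamma_n$ in $H_1(G;\R)$. The vectors $[\gamma_n]/n$ are bounded, so they have an accumulation point $\lambda$. Now let $[\chi]\in\mathcal C$. By Lemma \ref{lem:limit}(3), there is a quasi-geodesic ray converging to $\xi$ along which $\chi$ increases at a linear rate. By (H3) it lies at finite Hausdorff distance from $(\gamma_n)$, so $\liminf\chi(\gamma_n)/n>0$. Hence $\chi(\lambda)>0$. This shows that $\mathcal C$ is contained in the open hemisphere determined by $\lambda$.
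\end{proof}

\end{document}
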